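\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{subsection}
\newcommand{\newsection}{\par\medskip\noindent\refstepcounter{subsection}{\large\bf\thesubsection}\kern.4em}
\newenvironment{claim}[1]{\par\medskip\noindent{\large\bf #1:}\kern.4em\itshape}{\par\medskip}
\newenvironment{pf}[1][Proof]{\par\noindent\underline{#1:} }{\hfill$\Box$\par\medskip}
\newcommand{\remark}{\par\medskip\noindent{\large\bf Remark:}\kern.4em}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\hn}{\hat\nu}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

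\begin{document}

\begin{center}
{\LARGE Conformal Types of Compact CMC Surfaces Are Dense}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}\refstepcounter{subsection}\label{main}

The method of Dorfmeister, Pedit and Wu \cite{DPW} produces conformal maps of constant mean curvature (CMC) from a simply connected domain into $\R^3$ out of potentials
\begin{equation}\label{pot}
\xi=\lambda^{-1}\begin{pmatrix}0&f\\ E/f&0\end{pmatrix}dz .
\end{equation}
The Hopf differential is a constant multiple of $E\,dz^2$. Dorfmeister and Haak \cite{DH} reduced the integration of $\xi$ to the scalar equation
\begin{equation}\label{DHeq}
\psi''-\frac{f'}{f}\,\psi'-\lambda^{-2}E\psi=0
\end{equation}
and determined the pairs $(f,E)$ which give immersions without branch points. On a simply connected domain, the conformal structure and the Hopf differential can thus be prescribed. On a compact surface they are restricted by the monodromy, and one would like to know which of them occur.

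Compact CMC surfaces in $\R^3$ were constructed by Wente \cite{We} in genus one and by Kapouleas \cite{K1,K2} in every higher genus; see also \cite{JP}. Lawson \cite{La} found minimal surfaces of every genus in $S^3$. Tori are described by spectral curves \cite{Hi,Bo}, for which there are density results \cite{CS}. In higher genus the known constructions, including those by loop groups \cite{HHT}, rely on symmetries or work near a singular limit. We know of no result showing, even for one $g\ge2$, that the conformal types which occur are dense in some open subset of the moduli space $\mathcal M_g$. In contrast, every compact Riemann surface has a conformal minimal immersion into $S^4$ \cite{Br} (see \cite{Ca} for recent work in higher codimension), and the conformal types of CMC surfaces with Delaunay ends have been studied in \cite{MPP,Ku}.

In this paper we prove the following. Immersions never have branch points, and $\|Q\|=\int|Q|$.

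\begin{claim}{Theorem}
Let $g\ge2$. Fix a mean curvature $H\neq0$ in $\R^3$, or any mean curvature $H\in\R$ in $S^3$.
\begin{description}
\item[a)] Let $X$ be a compact Riemann surface of genus $g$ and $Q\ne0$ a holomorphic quadratic differential on $X$. Then there are compact Riemann surfaces $X_k$ of genus $g$ with conformal immersions of constant mean curvature $H$ and Hopf differential $Q_k$, such that
\[
(X_k,\,Q_k/\|Q_k\|)\longrightarrow(X,\,Q/\|Q\|).
\]
In particular, the conformal types of compact CMC surfaces in $\R^3$ are dense in $\mathcal M_g$, and so are those of compact minimal surfaces in $S^3$.
\item[b)] The Riemann surfaces which have a conformal immersion of constant mean curvature $H$ form a set of measure zero in $\mathcal M_g$.
\end{description}
\end{claim}

Part b) is easy; it shows that approximation is the most one can ask for in a). Neither can ``immersion'' be replaced by ``embedding'', by Alexandrov's theorem in $\R^3$ and by \cite{ChS} for minimal surfaces in $S^3$.

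The proof of a) has four steps:
\begin{enumerate}
\item Describe compact CMC surfaces by a global version of \eqref{DHeq}, in which the Riemann surface depends on $\lambda$ (section~\ref{sclosing}).
\item Show that a cylinder in the flat metric $|Q|$ can be stretched by a definite amount with an arbitrarily small change of the monodromy away from $\lambda=0$ (section~\ref{sstretch}). This is the main new step.
\item Deduce from Teichm\"uller dynamics that stretching one suitable surface gives a dense set (section~\ref{sdense}).
\item Construct such a surface in each genus (section~\ref{sexamples}).
\end{enumerate}
The appendix contains the passage from the monodromy to the immersion.

Several ideas come from earlier work. Families of flat connections on compact surfaces go back to Hitchin \cite{Hi} and, in higher genus, to S.~Heller \cite{He}. The use of the implicit function theorem for monodromy problems follows Traizet \cite{Tr}. Step 2 was suggested by the bubbletons of Sterling and Wente \cite{SW} and by $2\pi$-grafting \cite{Go}. Gupta and Baba \cite{Gu,BG} combined grafting with dense Teichm\"uller rays to treat projective structures with fixed holonomy, and cylinder stretches were studied by Wright \cite{Wr}. The surfaces in step 4 consist of trinoids \cite{SKKR} joined by long Delaunay pieces, in the spirit of \cite{K1,JP}. We construct them here because we need a nondegeneracy property and control of the Hopf differential.

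\section{Closing conditions for $\psi''+\lambda^{-1}q\psi=0$}\label{sclosing}

\newsection
Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, $G={\bf PSL}(2,\C)$ and $K={\bf PSU}(2)={\bf SO}(3)$. Let $\cQ$ be the bundle of holomorphic quadratic differentials over the Teichm\"uller space of $\Sigma$, and $\cQ^s$ the open set of differentials with simple zeros. Scalars act by $c(X,q)=(X,cq)$.

We fix reference projective structures which depend holomorphically on $X$, e.g.\ those of a Bers slice. For $(X,q)\in\cQ$, the quotients of solutions of $\psi''+q\psi=0$, written in reference charts, define a projective structure. This identifies $\cQ$ with the space of marked projective structures. The holonomy $\Hol(X,q)\in\Hom(\pi_1\Sigma,G)/G$ is nonelementary \cite{GKM}.

For a holomorphic map $x(\lambda)=(X_\lambda,q_\lambda)$ into $\cQ$ we consider the structures $\lambda^{-1}x(\lambda)$, i.e.\ the equations
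\begin{equation}\label{ode}
\psi''+\lambda^{-1}q_\lambda\psi=0\quad\mbox{on }X_\lambda .
\end{equation}
From now on $\lambda$ stands for the square of the parameter in \eqref{pot}.

\newsection\label{DPWth}
A {\em family} is a map from a complex manifold to $\Hom(\pi_1\Sigma,G)/G$ which locally has holomorphic lifts to $\Hom(\pi_1\Sigma,G)$. We fix $\varphi=0$ for $\R^3$ and $0<\varphi<\pi$ for $S^3$, and write $\lambda=e^{is}$ on the unit circle $S^1$. For a holomorphic lift $\rho_\lambda$ on a neighbourhood of $S^1$ the closing conditions are, for all $\gamma\in\pi_1\Sigma$:
\begin{description}
\item[(C1)] $\rho_\lambda(\gamma)\in K$ for $\lambda\in S^1$.
\item[(C2)] If $\varphi=0$, then $\rho_\lambda(\gamma)=I+O((\lambda-1)^2)$. If $\varphi>0$, then $\rho_{e^{is}}(\gamma)$, $-\varphi\le s\le\varphi$, is a contractible loop in $K$ based at $I$.
\end{description}
A {\em collar} is a set $A=\Delta_2\setminus\overline\Delta_1$, where $0\in\Delta_1\Subset\Delta_2\Subset\{|\lambda|<1\}$ are smooth Jordan domains. A holomorphic map $x:A\to\cQ$ is {\em closing}, if $\Hol(\lambda^{-1}x(\lambda))$ extends to a family on some $\{|\lambda|<1+\delta\}\setminus\overline\Delta_1$ which near $S^1$ has a lift satisfying (C1) and (C2). The extension need not come from a curve of projective structures. A {\em solution} is a holomorphic germ $x$ at $\lambda=0$ with $x(0)\in\cQ^s$, which is closing on small collars.

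\begin{claim}{Theorem}
Let $x$ be a solution and $x(0)=(X,q)$. Then $X$ has a conformal CMC immersion, into $\R^3$ with any given $H\ne0$ if $\varphi=0$, and into $S^3$ with $H=\cot\varphi$ if $\varphi>0$. Its Hopf differential is $q$ times a nonzero constant which depends only on $\varphi$ and $H$.
\end{claim}

The proof is a version of the DPW construction and is postponed to the appendix.

\newsection\label{toeplitz}
We need solutions which survive perturbations. Let $\cO(A)$ be the Banach space of bounded holomorphic maps $A\to\C^{6g-6}$. Cauchy's formula gives $\cO(A)=\cO^+\oplus\cO^-$, where elements of $\cO^+$ extend to $\Delta_2$, and elements of $\cO^-$ extend to the complement of $\overline\Delta_1$ and vanish at $\infty$. Let $\pi_-$ be the projection to $\cO^-$, the principal part.

An {\em unfolding} of $x^0\in\cO^+$ is a $C^1$ map $j\mapsto x^j\in\cO(A)$, defined near $0\in\cO^-$, with $\pi_-x^j=j$. It induces an unfolding on every collar $A'\Subset\Delta_1$: if $j$ is a principal part for $A'$, then $x^j-j$ is holomorphic on $\Delta_2$, and it is close to $x^0$ by the maximum principle. We call a solution {\em regular}, if in a chart of $\cQ$ and on some collar it has an unfolding which consists of closing maps. By the next lemma the chart is irrelevant.

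\begin{claim}{Lemma}
Let $x^j$ be an unfolding. Let $\Psi(\lambda,x)$ be holomorphic near the closure of the graph of $x^0$ over $\Delta_2$, with $\partial_x\Psi$ invertible. Then $\Psi(\lambda,x^j(\lambda))$ is an unfolding after a change of the parameter $j$.
\end{claim}
\begin{pf}
Put $J=\partial_x\Psi(\lambda,x^0(\lambda))$. As $J^{\pm1}$ preserve $\cO^+$, the derivative of $j\mapsto\pi_-\Psi(\lambda,x^j)$ at $0$ is $j\mapsto\pi_-(Jj)$. It has the inverse $j\mapsto\pi_-(J^{-1}j)$.
\end{pf}

\section{Stretching a flat cylinder}\label{sstretch}

\newsection
A point of $\cQ^s$ is a flat surface with cone angles $3\pi$. A maximal cylinder of parallel closed geodesics is {\em simple}, if each of its boundary components is a single saddle connection. Simple cylinders persist under small deformations. After multiplying $q$ by a constant, such a cylinder is
\[
\{0<\Im z<\Im w\}/\pi\Z,\qquad q=dz^2,
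\]
with zeros of $q$ at $z=0$ and $z=w$. We may replace $w$ by any point of the upper half plane and leave the rest of the surface unchanged. The change $w\mapsto w+i\sigma$, $\sigma\ge0$, is called a {\em stretch}.

Period coordinates give a family $S(y,w)$ of such normalized surfaces, with $y$ in a small ball around $0\in\C^{6g-8}$ describing the complement of the cylinder, such that $(y,w,c)\mapsto cS(y,w)$ is locally biholomorphic. We put
\[
p=(y,w,\nu),\qquad P(p)=\nu^2S(y,w),\qquad\rho(p)=\Hol P(p),\qquad\iota(y,w,\nu)=(y,w,-\nu).
\]
In the flat coordinate the structure $P(p)$ is given by Hill's equation
\begin{equation}\label{hill}
\psi''+(\nu^2+V(z))\psi=0,
\end{equation}
where $2V$ is the Schwarzian derivative of a reference chart. The function $V$ is $\pi$-periodic, independent of $\nu$, and holomorphic on the closed cylinder except at the two zeros. Since $z^{2/3}$ is a holomorphic coordinate at the zero $z=0$,
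\begin{equation}\label{Vsing}
V(z)=\frac5{36z^2}+O(|z|^{-2/3}),
\end{equation}
and similarly at $z=w$. All estimates below are uniform for $(y,w)$ in compact sets, and all objects depend holomorphically on $p$.

\newsection\label{floquet}
We call $p$ {\em nonresonant}, if $|\nu|$ is large and $\operatorname{dist}(\nu,\Z)\ge1/100$.

\begin{claim}{Lemma}
For nonresonant $p$, equation \eqref{hill} has solutions
\[
\psi_\pm=\exp\Big(\pm i\nu z+\int_{w/2}^zr_\pm\Big),
\]
where $r_\pm$ is $\pi$-periodic and $O(|\nu|^{-1})$ on any given compact subcylinder. Their multipliers are $e^{\pm i\pi\hn}$ with $\hn=\nu+O(|\nu|^{-1})$. The developing map $D=\psi_+/\psi_-$ has the form
\[
D=e^{2i\hn\zeta},\qquad\zeta(z+\pi)=\zeta(z)+\pi,\qquad\zeta=z+O(|\nu|^{-2}).
\]
The involution $\iota$ changes $(\hn,\zeta,D)$ into $(-\hn,\zeta,1/D)$.
\end{claim}
\begin{pf}
We have to solve $r_\pm=-(\partial\pm2i\nu)^{-1}(V+r_\pm^2)$. We work in the Banach algebra of series $\sum c_me^{2imz}$ with the norm $\sum|c_m|\sup|e^{2imz}|$, the supremum being taken over the subcylinder. There $\|(\partial\pm2i\nu)^{-1}\|\le50$, and
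\[
(\partial\pm2i\nu)^{-1}V=\pm\frac1{2i\nu}\big(V-(\partial\pm2i\nu)^{-1}V'\big)=O(|\nu|^{-1}).
\]
The contraction principle gives unique small solutions, and $r_-(\nu)=r_+(-\nu)$. The mean values of $r_\pm$ are opposite, because the Wronskian is constant. The remaining statements follow.
\end{pf}

\newsection\label{flow}
Let $h$ be a M\"obius transformation which commutes with the holonomy of the core curve of the cylinder. We cut the flat $\C P^1$-bundle of $P(p)$ along the core and reglue it, composing the developing map above the cut with $h$. Let $\rho(p;h)$ be the new monodromy. If $p$ is nonresonant and $h$ is $D\mapsto bD$, we write $\rho(p;b)$.

\begin{claim}{Lemma}
For nonresonant $p$, and $w+t$ in a compact subset of the upper half plane, there is a holomorphic local flow $\Phi(p,t)=(y,w+t,\nu)+O(|\nu|^{-1})$, which commutes with $\iota$, preserves $\hn$, and satisfies
\begin{equation}\label{floweq}
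\rho(\Phi(p,t);b)=\rho(p;e^{2i\hn t}b).
\end{equation}
\end{claim}
\begin{pf}
Let $Y\subset S(y,w)$ be the complement of the cylinder together with two thin strips along its boundary. The surface $S(y,w+t)$ arises by attaching a straight cylinder to these strips with the maps $z\mapsto z$ and $z\mapsto z+t$. We use the maps $\zeta$ and $\zeta+t$ instead. We keep the structure $P(p)$ on $Y$, and give the straight cylinder the developing map $e^{2i\hn z}$. The result is a projective structure $(X',q')$ with holonomy $\rho(p;e^{2i\hn t})$.

The attaching maps were changed by $O(|\nu|^{-2})$. On $Y$ we have $q'=\nu^2q+O(1)$, the error being the difference of two reference structures. A holomorphic quadratic differential is determined by its restriction to $Y$. Hence $\nu^{-2}(X',q')$ is within $O(|\nu|^{-2})$ of $S(y,w+t)$. Therefore $(X',q')=P(p')$ for a unique point $p'=(y,w+t,\nu)+O(|\nu|^{-1})$, and we set $\Phi(p,t)=p'$.

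The developing map $D'$ of Lemma~\ref{floquet} for $p'$ diagonalizes the same core holonomy as $D$. So it is a constant multiple of $D^{\pm1}$, and the logarithmic derivatives show that the sign is $+$. This gives the invariance of $\hn$, equation \eqref{floweq} and the flow property.
\end{pf}

\newsection\label{double}
If $b$ has a pole at an integer $\nu=n$, one expects $\rho(p;b)$ to become singular. The next lemma, on which the whole construction rests, gives a regluing with a double pole which is nevertheless holomorphic. Put
\[
\beta(\nu)=\frac{\sin^2(\pi\nu+\pi/6)}{\sin^2\pi\nu}.
\]

\begin{claim}{Lemma}
Let $n$ be a large positive integer. For $|\nu-n|\le1/10$ there is a M\"obius transformation $h(p)$, holomorphic in $p$, which commutes with the core holonomy. For $1/100\le|\nu-n|\le1/10$ it is given by $D\mapsto b(p)D$, where
\begin{equation}\label{bas}
b(p)=e^{2i\nu w}\beta(\nu)\,(1+O(1/n)).
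\end{equation}
\end{claim}
\begin{pf}
We regard the developing map as sending a point to the line of solutions which vanish there. For the zero $z=0$ this line is spanned by the solution $e_0$ of \eqref{hill} which behaves like $z^{5/6}$. We normalize $e_0$ to be asymptotic at $0$ to $(\pi\nu z/2)^{1/2}J_{1/3}(\nu z)$, which solves \eqref{hill} for $V=5/(36z^2)$. The remainder in \eqref{Vsing} is integrable, and on a segment starting at $0$ the kernel of the corresponding Volterra equation is $O(n^{-1}e^{|\Im\nu(z-z')|})$. Together with the asymptotics of $J_{1/3}$ this gives
\[
e_0(z)=\cos(\nu z-5\pi/12)+O(n^{-1}e^{|\Im\nu z|})\quad\mbox{at }z=\pi/2\mbox{ and }z=w/2,
\]
and $e_0(z)=e^{5\pi i/6}\cos(-\nu z-5\pi/12)+O(1/n)$ at $z=-\pi/2$. The formulas may be differentiated, at the cost of a factor $n$ in the errors. Let $(T\psi)(z)=\psi(z-\pi)$. Evaluating the Wronskian $W(f_1,f_2)=f_1f_2'-f_1'f_2$ at $\pi/2$ we get
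\begin{equation}\label{wr}
W(e_0,Te_0)=-e^{5\pi i/6}\,\nu\sin(\pi\nu+\pi/6)+O(1).
\end{equation}
This does not vanish for $|\nu-n|\le1/10$, so $e_0$ is a cyclic vector of $T$. The substitution $z\mapsto w-z$ shows the same for the solution $e_1$ belonging to the zero $z=w$. Hence there is a unique operator $c_0+c_1T$ which maps $e_0$ to $e_1$. It is invertible and holomorphic in $p$. Let $h(p)$ be the induced M\"obius transformation.

For nonresonant $p$ it multiplies $D$ by $b=D(w)/D(0)$. Write $e_0=a_+\psi_++a_-\psi_-$, so that $D(0)=-a_-/a_+$. Evaluating $W(\psi_+,e_0)$ at $w/2$ gives $a_-=\frac12e^{5\pi i/12}(1+O(1/n))$. Moreover,
\[
W(e_0,Te_0)=4\nu\,a_+a_-\sin\pi\nu\;(1+O(1/n)).
\]
With \eqref{wr} we obtain
\[
D(0)=-\frac{a_-^2}{a_+a_-}=\frac{\sin\pi\nu}{\sin(\pi\nu+\pi/6)}\,(1+O(1/n)).
\]
The substitution $z\mapsto w-z$ gives the same formula for $e^{2i\nu w}/D(w)$. This proves \eqref{bas}.
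\end{pf}

\newsection\label{pieces}
We now place such poles at many consecutive integers. For small $\eps>0$ and large $N$ put
\[
I=\Z\cap[N,(1+\eps)N],\qquad\sigma_N=2\sum_{m\in I}\frac1m,\qquad
B(\nu)=e^{-2\sigma_N\nu}\prod_{m\in I}\Big(\frac{m+\nu}{m-\nu}\Big)^2 .
\]
Then $B(-\nu)=1/B(\nu)$ and $\sigma_N\to2\log(1+\eps)$. The function $B$ has two contrasting properties. On bounded sets $\log B=O(N^{-2})$. On the other hand, for fixed $N$, the function $s_\infty(\nu)=(2i\nu)^{-1}\log B(\nu)$ is even and holomorphic near $\nu=\infty$, with
\[
s_\infty(\infty)=i\sigma_N .
\]
Here and in the next formula we take logarithms which are real on the real axis. For $n\ge1$ and $|\nu-n|\le1/8$ define the holomorphic function
\[
s_n(\nu)=\frac{\log B(\nu)}{2i\nu}\quad(n\notin I),\qquad
s_n(\nu)=\frac{\log(B(\nu)/\beta(\nu))}{2i\nu}\quad(n\in I).
\]
If $n\le N/2$, the factor with index $m$ contributes $O(|\nu|/N)$ to the logarithm. If $n>N/2$, it contributes $O(\log(1+4N/|m-n|))$ for $m\ne n$, and together with $\beta$ it contributes $O(\log N)$ for $m=n$. Hence, for large $N$ and all $n$,
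\begin{equation}\label{sn}
|s_n|\le C\eps+\frac CN\sum_{1\le k\le\eps N+1}\log\Big(1+\frac{4N}k\Big)\le C'\eps\log\frac1\eps ,
\end{equation}
with absolute constants. We let $(y,w)$ vary near $(0,w_0)$ and take $\eps$ so small that the right hand side is less than $\frac14\Im w_0$.

Fix a large integer $R$. For nonresonant $p$ with $|\nu|\ge R$ we define the family
\[
\chi(p)=\rho(p;B(\hn)).
\]
It is invariant under $\iota$. For $n>R$ we define a family $\chi_n$ on the whole disk $|\nu-n|\le1/10$ by
\begin{align*}
\chi_n(p)&=\rho(p_n), & p_n&=(y,\;w+s_n(\nu),\;\nu), & n&\notin I,\\
\chi_n(p)&=\rho(p_n;h(p_n)), & p_n&=(y,\;\tfrac12(w+s_n(\nu)),\;\nu), & n&\in I.
\end{align*}
We compare $\chi_n$ with $\chi$ on $1/50\le|\nu-n|\le1/10$. Let $w_n$ be the middle entry of $p_n$, evaluate $\hn$ and $b$ at $p_n$, and put
\[
t_n=-s_n(\hn)\quad(n\notin I),\qquad t_n=-s_n(\hn)+\frac1{2i\hn}\log\frac b{\beta(\hn)}\quad(n\in I).
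\]
By \eqref{bas} the last logarithm can be chosen as $2i\nu w_n+O(1/n)$. In both cases $t_n=w-w_n+O(1/n)$, and $e^{2i\hn t_n}B(\hn)$ equals $1$ and $b$, respectively. So by Lemma~\ref{flow} the map $\Gamma_n(p)=\Phi(p_n,t_n)$ satisfies
\begin{equation}\label{trans}
\chi_n=\chi\circ\Gamma_n,
\end{equation}
and $\Gamma_n(p)-p=O(1/n)$ uniformly in $N$. For $n<-R$ we define $\chi_n$ and $\Gamma_n$ by means of $\iota$. Finally we put $\chi_0=\rho$ on $|\nu|<R+1$. Then \eqref{trans} holds on $R+\frac14\le|\nu|\le R+\frac34$ with $\Gamma_0(p)=\Phi(p,-(2i\hn)^{-1}\log B(\hn))$.

For each fixed $n$ we have $\Gamma_n\to\operatorname{id}$ as $N\to\infty$, since $\log B\to0$ on bounded sets. By dominated convergence,
\begin{equation}\label{l2}
\sum_n\sup|\Gamma_n-\operatorname{id}|^2\longrightarrow0\qquad(N\to\infty).
\end{equation}

\newsection\label{glue}
Next we join these pieces.

\begin{claim}{Proposition}
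For large $N$ there is an $\iota$-invariant family $\chi^N$, defined for $(y,w)$ in a fixed neighbourhood of $(0,w_0)$ and all $\nu\in\C$, with the following properties.
\begin{description}
\item[a)] For $|\nu|<R$ we have $\chi^N=\rho\circ U^N$, where $U^N\to\operatorname{id}$ uniformly as $N\to\infty$.
\item[b)] Near $\nu=\infty$ we have $\chi^N=\rho\circ\Psi^N$, where $\Psi^N(p)-(y,w+i\sigma_N,\nu)\to0$ as $\nu\to\infty$.
\end{description}
The maps $U^N$ and $\Psi^N$ are holomorphic and commute with $\iota$.
\end{claim}
\begin{pf}
Let $A_n=\{1/30<|\nu-n|<1/20\}$ for $|n|>R$, and $A_0=\{R+\frac13<|\nu|<R+\frac23\}$. We treat $(y,w)$ as a parameter. Consider sequences $f=(f_n)$ of bounded holomorphic maps $f_n:A_n\to\C^{6g-6}$ with $\|f\|^2=\sum\sup|f_n|^2<\infty$. Let $f_n^-$ be the principal part of the Laurent series of $f_n$, and
\[
u=\sum_mf_m^-,\qquad u_n=u-f_n .
\]
Outside the inner circle of $A_m$ we have $|f_m^-(\nu)|\le C\sup|f_m|/(1+|\nu-m|)$, with $C$ depending only on $R$. So $u$ is holomorphic outside all the inner circles, and $u_n$ extends holomorphically to the disk bounded by the outer circle of $A_n$. By the Cauchy--Schwarz inequality all these maps are bounded by $C\|f\|$, and they tend to $0$ as $\nu\to\infty$.

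By \eqref{l2} and Cauchy's estimates, the system
\[
f_n=(\Gamma_n-\operatorname{id})(p+u_n)
\]
is, for large $N$, the fixed point equation of a contraction of a small ball. Its solution is holomorphic in $(y,w)$, compatible with $\iota$, and tends to $0$ as $N\to\infty$. It satisfies $p+u=\Gamma_n(p+u_n)$ on $A_n$. By \eqref{trans} the families $\chi(p+u)$ and $\chi_n(p+u_n)$ agree there, so they define a family $\chi^N$. Part a) holds with $U^N(p)=p+u_0$.

For large $|n|$ we have $\pm n\notin I$ and $s_n=s_\infty$. For large $|\nu|$ put
\[
\Psi^N(p)=\Phi\big(p+u,\;s_\infty(\hn(p+u))\big)
\]
outside the inner circles, and $\Psi^N(p)=(p+u_n)_n$ on the disk around $n$. The two definitions agree on $A_n$, because $\Gamma_n(p)=\Phi(p_n,-s_\infty(\hn))$ and $\Phi$ is a flow which preserves $\hn$. Now b) follows from Lemma~\ref{flow}.
\end{pf}

\newsection\label{stretchth}
Let $\cR$ be the closure in $\cQ^s$ of the set of values $x(0)$ of regular solutions. The result of this chapter is

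\begin{claim}{Theorem}
If $S\in\cR$ has a simple cylinder, then all stretches of this cylinder lie in $\cR$.
\end{claim}
\begin{pf}
First let $S=x(0)=c_0S(0,w_0)$ for a regular solution $x$. We use the chart $(y,w,c)$. The structure $\lambda^{-1}x$ is $P(y,w,\nu)$ with $\nu^2=c/\lambda$. By this substitution $\chi^N$ becomes a family in $(\lambda,y,w,c)$, and $U^N$, $\Psi^N$ become $\lambda$-dependent maps of $(y,w,c)$. By Proposition~\ref{glue}~b), $\Psi^N$ extends holomorphically to $\lambda=0$, where it equals
\[
(y,w,c)\mapsto(y,w+i\sigma_N,c).
\]

Choose a small collar $A$, an unfolding $x^j$ by closing maps on $A$, and then $R>2\sup_A|\nu|$. As $N\to\infty$, the map $j\mapsto\pi_-(U^N)^{-1}(x^j)$ tends to the identity in $C^1$ on a fixed ball. So for large $N$ we obtain an unfolding $\tilde x^m=(U^N)^{-1}(x^{j(m)})$, and $\tilde x^0\to x$ as $N\to\infty$.

Fix $N$. Take a collar $A'$ so close to $0$ that, on and inside $A'$, the map $\Psi^N$ is defined and locally biholomorphic along $\tilde x^0$. For small principal parts $m$ on $A'$, the map $\Psi^N(\tilde x^m)$ is closing. Indeed, its holonomy extends from $A'$ to $A$ as $\chi^N(\tilde x^m)$, and on $A$ this is the holonomy of the closing map $x^{j(m)}$. By Lemma~\ref{toeplitz}, $\Psi^N(\tilde x^0)$ is a regular solution. As $N\to\infty$, its value at $0$ tends to the stretch of $S$ by $2\log(1+\eps)$.

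By \eqref{sn}, the admissible range of $\eps$ depends only on a lower bound for $\Im w_0$. Hence the conclusion passes to all $S\in\cR$. Stretching increases $\Im w_0$, so we can iterate and reach every stretch.
\end{pf}

\section{Density of the conformal types}\label{sdense}

\newsection\label{seed}
To apply Theorem~\ref{stretchth} we need a surface to start from.

\begin{claim}{Proposition}
For all $g\ge2$ and $0\le\varphi<\pi$, the set $\cR$ contains a surface with $3g-3$ disjoint simple cylinders.
\end{claim}

We postpone the proof to section~\ref{sexamples}.

\newsection\label{orbit}
The group ${\bf GL}^+(2,\R)$ acts on the quotient of $\cQ^s$ by the mapping class group, which is connected. Local coordinates are given by the class of $\sqrt q$ in $H^1_-(\hat X,\C)$, the anti-invariant cohomology of the double cover defined by $\sqrt q$. This space has dimension $6g-6$. As all zeros are simple, there are no further relative periods, and the intersection form is nondegenerate on it. We use the following theorems, applied to the double covers.
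\begin{description}
\item[(i)] Every orbit closure is an affine invariant submanifold; in particular it is locally a finite union of subspaces defined by real linear equations in the periods. There are only countably many of these submanifolds \cite[Theorem 2.1, Proposition 2.16]{EMM}.
\item[(ii)] The intersection form is nondegenerate on the image in absolute cohomology of the tangent space of an affine invariant submanifold \cite[Theorem 1.4]{AEM}.
\item[(iii)] For every flat surface and almost every direction, the Teichm\"uller ray is equidistributed in the unit area part of the orbit closure \cite[Theorem 1.1]{CE}.
\end{description}

\begin{claim}{Lemma}
The set $\cR$ contains a surface with dense ${\bf GL}^+(2,\R)$-orbit.
\end{claim}
\begin{pf}
Stretch the cylinders in Proposition~\ref{seed} independently. By Theorem~\ref{stretchth} all resulting surfaces lie in $\cR$. Suppose that none has a dense orbit. By (i) and Baire's theorem, an open set of them lies in one proper affine invariant submanifold, and in one of its local linear pieces $\mathcal T$.

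Stretching a cylinder moves the periods by a multiple of the class dual to the anti-invariant lift of its core. So $\mathcal T$ contains the span $\mathcal L$ of these $3g-3$ classes. They are independent, since a saddle connection which crosses one cylinder meets no other. They have zero intersection numbers, since the cores are disjoint. Thus $\mathcal L$ is Lagrangian, and $\mathcal T^\perp\subset\mathcal L\subset\mathcal T$. By (ii), $\mathcal T^\perp=0$. So the submanifold is open and closed, a contradiction.
\end{pf}

\newsection
We can now give the

\medskip
\begin{pf}[Proof of Theorem~\ref{main} a)]
Let $S$ be as in Lemma~\ref{orbit} and choose a direction as in (iii). For $k\ge1$ let $S^k$ arise by stretching all of $S$ by the factor $k$ perpendicularly to this direction. After normalizing the area, the surfaces $S^k$ enter every open set of the moduli space for arbitrarily large $k$. By Theorem~\ref{DPWth} it suffices to show $S^k\in\cR$ for every $k$.

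For $\delta>0$, consider the unit area surfaces which have a simple cylinder of area $>1-\delta$ and circumference $<1$. They form an open set, and stretching any simple cylinder shows that it is not empty. It therefore contains the normalized $S^l$ for arbitrarily large $l$. On $S$, the core of the corresponding cylinder has a perpendicular component $O(l^{-1/2})$, while its length is bounded below. So $S$ has simple cylinders $C_m$ whose directions tend to the chosen one and whose complements have area tending to $0$.

Fix $k$. Let $S_m\in\cR$ arise by multiplying the height of $C_m$ by $k$, and let $S_m'$ arise by applying the same linear map to all of $S$. Then $S_m'\to S^k$. The natural map $S_m'\to S_m$ is $k$-quasiconformal, and it preserves the quadratic differentials outside a set of area tending to $0$. Its Beltrami coefficient is thus bounded away from $1$ and tends to $0$ in measure. Hence the Riemann surfaces of $S_m$ converge to that of $S^k$, and the maps converge to the identity, uniformly and in $W^{1,2}$. The differentials of $S_m$ have bounded area, and each of their limits agrees almost everywhere with that of $S^k$. So $S_m\to S^k$, and $S^k\in\cR$.
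\end{pf}

\newsection
The second part of the theorem is independent of the rest of the paper.

\medskip
\begin{pf}[Proof of Theorem~\ref{main} b)]
The mean curvature of normal graphs is a real analytic Fredholm map. So, up to reparametrization, the immersions of $\Sigma$ with mean curvature $H$ form a countable union of finite dimensional real analytic manifolds. By Sard's theorem it suffices to show that the conformal structure is nowhere a submersion on them.

Consider a path of such immersions $f$, with normal $\mathbf n$, Hopf differential $Q\ne0$ and velocity $\mu$ in Teichm\"uller space. Along a path of harmonic maps, the derivative of the energy is a fixed nonzero multiple of the real part of the pairing of $\mu$ with the Hopf differential of the map.

In $\R^3$ the Gauss map is harmonic, its Hopf differential is a nonzero real multiple of $Q$, and its energy is $2H^2\operatorname{Area}+\mbox{const}$. The Jacobi operator annihilates the normal velocity and maps $\langle f,\mathbf n\rangle$ to a nonzero constant. So the normal velocity has integral zero, and the area is constant. Hence $\Re\int\mu Q=0$.

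In $S^3={\bf SU}(2)$ the two Gauss maps $f^{-1}\mathbf n$ and $\mathbf nf^{-1}$ are harmonic and have the same energy. Up to a common real factor their Hopf differentials are $(H\pm i)Q$. Hence $\Im\int\mu Q=0$.
\end{pf}

\section{Three examples}\label{sexamples}

\newsection\label{plumb}
In this chapter we prove Proposition~\ref{seed}. After some preparations we treat $S^3$, then $\R^3$ with $g\ge3$, and finally $\R^3$ with $g=2$.

Take a connected trivalent graph without loops, with $2g-2$ vertices $v$ and $3g-3$ edges $e$. The ends of $e$ will be called $v$ and $v'$. To each vertex we assign a sphere with three punctures, and M\"obius coordinates $z_{v,e}$ vanishing at them. For $a=(a_e)$ let $Q_v(a)$ be the quadratic differential with at most double poles at the punctures and leading terms $-\frac14a_e\,z_{v,e}^{-2}dz_{v,e}^2$. It is linear in $a$. The hypergeometric equation $\psi''+Q_v(a)\psi=0$ has the exponent differences $\alpha_e=\sqrt{1+a_e}$. If $\alpha_e\notin\Z\setminus\{0\}$, its Frobenius solutions give a local coordinate $\zeta_{v,e}=z_{v,e}+O(z_{v,e}^2)$, holomorphic in $a$, such that
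\[
Z_{v,e}=\zeta_{v,e}^{\alpha_e}
\]
is a developing map. For $\alpha_e=0$ one takes $\log\zeta_{v,e}$ instead.

We glue the flat $\C P^1$-bundles of these equations by $Z_{v,e}Z_{v',e}=T_e\in\C^*$ and call the monodromy $\rho[a,T]$. It is unchanged by $(\alpha_e,T_e)\mapsto(-\alpha_e,1/T_e)$. It stays holomorphic at $\alpha_e=0$ if $T_e=e^{\alpha_e\ell}$ with $\ell$ holomorphic, since the gluing is then $\log\zeta_{v,e}+\log\zeta_{v',e}=\ell$.

For small $t=(t_e)$ let $X_t$ be the curve defined by $z_{v,e}z_{v',e}=t_e$. This is the universal deformation of the stable curve $X_0$. The gluing maps are M\"obius transformations, so $X_t$ carries a Schottky projective structure. Choose a holomorphic frame $q_e(t)$ for the sections of the square of the dualizing sheaf, with $\sum a_eq_e(0)=(Q_v(a))_v$. Let $P[t,a]$ be the Schottky structure plus $\sum a_eq_e(t)$. Markings are given by a choice of $\log t$.

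\begin{claim}{Lemma}
Let $a$ vary in a compact set on which no $\alpha_e$ is an integer. For small $t$ and $T_e=t_e^{\alpha_e}$ we have $\rho[a,T]=\Hol P[t',a']$, where $(\log t',a')-(\log t,a)$ is holomorphic in $(t,a)$ near $t=0$ and vanishes for $t=0$.
\end{claim}
\begin{pf}
Gluing by $\zeta_{v,e}\zeta_{v',e}=t_e$ gives a projective structure with holonomy $\rho[a,T]$. The underlying curves form a holomorphic family of stable curves, so they are $X_{t'}$ with $t'$ holomorphic in $(t,a)$. The node $e$ persists exactly for $t_e=0$, and $d\zeta/dz=1$ at the punctures. Hence $t_e'=t_e(1+O(|t|))$. The difference from the Schottky structure is a holomorphic section of the square of the relative dualizing sheaf outside the nodes. It extends across them by Hartogs' theorem. So it equals $\sum a_e'q_e(t')$, with $a'$ holomorphic and $a'=a$ for $t=0$.
\end{pf}

\newsection\label{vertex}
Put $a=\kappa\tau$, with $\kappa$ near $0$ and $\tau$ near a real vector $\tau^*$ with nonzero entries, and take $\alpha_e$ near $1$. The functions $Z_{v,e}$ are holomorphic in $(\kappa,\tau)$ also at $\kappa=0$. Indeed, the only small denominator in the Frobenius recursion is $1-\alpha_e=-\kappa\tau_e/(1+\alpha_e)$, and its numerator is divisible by $\kappa$. For $\kappa=0$, $Z_{v,e}$ is a M\"obius coordinate vanishing at the puncture.

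Label the edges at $v$ cyclically by $1,2,3$, and choose the branches of $Z_1,Z_2,Z_3$ such that the three local monodromies have product $I$. They are $Z_e\mapsto e^{2i\delta_e}Z_e$ with $\delta_e=\pi(\alpha_e-1)$. If $Z_2=(\mathsf AZ_1+\mathsf B)/(\mathsf CZ_1+\mathsf D)$, then the trace of the product of the first two gives
\begin{equation}\label{cross}
-\frac{\mathsf{BC}}{\mathsf{AD}}=\frac{\cos\delta_3-\cos(\delta_1+\delta_2)}{\cos(\delta_1-\delta_2)-\cos\delta_3}
=\frac{(\tau_1+\tau_2)^2-\tau_3^2}{\tau_3^2-(\tau_1-\tau_2)^2}+O(\kappa).
\end{equation}
Until section~\ref{genus2} we assume that the $|\tau^*_e|$ satisfy the strict triangle inequalities at each vertex. Then \eqref{cross} is positive for real $(\kappa,\tau)$. Define the holomorphic function $c_{v,1}$ by
\begin{equation}\label{cdef}
c_{v,1}^2=-\mathsf{AC}/\mathsf{BD},
\end{equation}
with the sign for which $-c_{v,1}\mathsf B/\mathsf A>0$. Define $c_{v,2}$ and $c_{v,3}$ cyclically. In the coordinate $c_{v,1}Z_1$ the fixed points of the second monodromy are antipodal, so all three monodromies are rotations. The invariant round metric is unique for $\kappa\neq0$. Hence, for real $(\kappa,\tau)$, the three coordinates $c_{v,e}Z_{v,e}$ differ by rotations. Written in these coordinates, $\rho[\kappa\tau,T]$ takes values in $K$ as soon as
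\begin{equation}\label{unitary}
c_{v,e}\,c_{v',e}\,T_e=e^{i\theta_e},\qquad\theta_e\in\R .
\end{equation}

Let $n_{v,e}\in S^2$ be the point $Z_{v,e}=0$. The local monodromy is the rotation by $2\delta_e$ about $n_{v,e}$, so $\sum_e\tau_en_{v,e}=O(\kappa)$. The gluing along $e$ takes $n_{v',e}$ to $-n_{v,e}$, and $\theta_e$ is the dihedral angle about this axis between the half planes which contain the next vector at $v$ and at $v'$.

A {\em flow} $F$ is a collection of vectors $F_{v,e}=\tau_en_{v,e}\in\R^3$, $|n_{v,e}|=1$, with
\[
F_{v',e}=-F_{v,e},\qquad\sum_eF_{v,e}=0 .
\]
The signs of the weights $\tau_e$ are kept fixed. Flows with nondegenerate triangles form, modulo rotations, a manifold $\cY$ of dimension $3g-3$. On it the weights $\tau(F)$ and the dihedral angles $\theta(F)$ are real analytic. If $\kappa=0$ and $(\tau,\theta)=(\tau(F),\theta(F))$, then the monodromy is trivial, since all vertex spheres can be identified so that every gluing is the identity.

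\newsection\label{loops}
We now let these data depend on $\lambda$. We assume:
\begin{description}
\item[(A)] At each vertex two of the $\tau_e^*$ are positive and different, and the third is negative. No quotient $\tau_e^*/\tau_{e'}^*$ equals $1-n^2$ with an integer $n\ge2$.
\end{description}
Then there are smooth Jordan domains $\Delta_1\Subset\Delta_2$ such that $\Delta_1$ contains $0$ and all points $\tau^*_e/(n^2-1)$, $n\ge2$, while $\overline\Delta_2$ contains none of the points $-\tau_e^*$. We fix a small $\eps>0$, and put
\[
A=\eps(\Delta_2\setminus\overline\Delta_1),\qquad\Omega=\{|\lambda|\le1\}\setminus\eps\overline\Delta_1,\qquad
\kappa=\eps(\lambda+\lambda^{-1}-2\cos\varphi).
\]
Our parameters are real vectors $u$ near $\tau^*$ and $\gamma$, positive integers $M_e$, and a small principal part $(l,j)\in\cO^-$ on $A$. Let
\[
\tau_e(\lambda)=u_e+j_e(\lambda)+\overline{j_e(1/\bar\lambda)},\qquad a=\kappa\tau .
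\]
On $S^1$ both $\kappa$ and $\tau$ are real. On $\Omega$ we have $\alpha_e^2=1+\eps\tau_e/\lambda+O(\eps)$. So $\alpha_e^2$ has exactly one zero $b_e\approx-\eps u_e$ in $\Omega$. It lies outside $A$, and $\alpha_e$ is an integer only at $b_e$ and at the zeros of $\kappa$. Put
\[
k_e=\sqrt{1-b_e/\lambda},\qquad U_e=\frac{k_e-1}{k_e+1}.
\]
We choose the signs of the roots together, so that $\alpha_e/k_e$ is holomorphic and close to $1$ on $\Omega$. With $\log U_e=0$ at $\lambda=0$, the function $k_e^{-1}\log U_e$ is holomorphic on $\eps\Delta_2$. Define
\begin{equation}\label{Tdef}
T_e=U_e^{-2M_e}e^{\alpha_eh_e}\ \mbox{ on }\Omega,\qquad
\log t_e=h_e-2M_e\,\alpha_e^{-1}\log U_e\ \mbox{ on }A .
\end{equation}
Here $h_e$ is the holomorphic function on $\Omega$ determined by three conditions: $\pi_-\log t_e=l_e$; equation \eqref{unitary} holds on $S^1$; and $\Im h_e$ has mean value $\gamma_e$ on $S^1$. The first condition prescribes $\pi_-h_e$. The second prescribes $\Re h_e$ on $S^1$, and is a Dirichlet problem with real analytic data.

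A change of sign of $k_e$ and $\alpha_e$ inverts $T_e$. Near $b_e$ we have $T_e=e^{\alpha_e\ell}$ with $\ell$ holomorphic. Hence $\rho[a,T]$ is a family on a neighbourhood of $\Omega$. It satisfies (C1), and $T_e=t_e^{\alpha_e}$ on $A$. On $S^1$,
\begin{equation}\label{theta}
\theta_e(s)=M_e\,\Theta_e(s;u,j)+\Theta_e^0(s;u,j,l)+\gamma_e\alpha_e,
\end{equation}
where $\Theta_e$ and $\Theta_e^0$ are real analytic and independent of the integers $M_e$.

We compute $\Theta_e$ for $j=0$. It then depends only on $s$ and $u_e$. Near $S^1$ we have $U_e=\frac{\eps u_e}{4\lambda}(1+O(\eps))$ and $\alpha_e=1+\frac12\kappa u_e+O(\eps^2)$. So the coefficient of $M_e$ in $h_e$ is
\[
2\log|\eps u_e/4|\,\big(1-\eps u_e(\lambda-\cos\varphi)\big)+O(\eps).
\]
Therefore, up to a multiple of $2\pi$,
\begin{equation}\label{Theta}
\Theta_e=2s+2u_e\,\eps\log(1/\eps)\sin s+O(\eps),
\end{equation}
and the derivatives of the error in $s$ and $u_e$ are $O(\eps)$ as well. As $\alpha_e^{-1}\log U_e$ is bounded on $A$ independently of $\eps$, we also get, for small $\eps$, small $(l,j)$ and large $M_e$,
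\begin{equation}\label{tsmall}
|t_e|\le e^{-M_e}\quad\mbox{on }A .
\end{equation}

\newsection\label{reduce}
We keep $\eps$ fixed, put $M_e=\lfloor m_eM\rfloor$ with constants $m_e>0$, and let $M\to\infty$.

\begin{claim}{Lemma}
Suppose that for large $M$ one can choose $(u,\gamma)$ as a $C^1$ function of $(l,j)$, $\|(l,j)\|<M^{-3}$, such that $\rho[a,T]$ satisfies {\rm(C2)}. Suppose that its derivative is bounded by a power of $M$, and that $u\to\tau^*$. Then for large $M$ there is a regular solution $x$ such that $x(0)$ has $3g-3$ disjoint simple cylinders.
\end{claim}
\begin{pf}
On $A$, the map $(\log t,\tau)$ has the principal part $(l,j)$. By Lemma~\ref{plumb}, $\rho[a,T]=\Hol P[t',\kappa\tau']$ there. By \eqref{tsmall}, the difference of $(\log t',\tau')$ and $(\log t,\tau)$ is exponentially small in $M$, together with its derivative in $(l,j)$. So by the inverse function theorem $(\log t',\tau')$ is an unfolding after a change of parameter. Its central member is holomorphic on $\eps\Delta_2$. By the maximum principle, $t'\to0$ and $\tau'\to\tau^*$ there. The map
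\[
(\log t',\tau')\mapsto x=\lambda\,P[t',\kappa\tau']\in\cQ
\]
is holomorphic also at $\lambda=0$, where it equals $(X_{t'},\,\eps\sum\tau_e'q_e(t'))$, and it is locally biholomorphic. By Lemma~\ref{toeplitz}, $x$ is a regular solution, provided that $x(0)\in\cQ^s$.

Away from the nodes, $x(0)$ tends to the differentials $\eps Q_v(\tau^*)$. Let $\tau_1,\tau_2>0>\tau_3$ be the entries of $\tau^*$ at $v$. Up to a factor, the discriminant of the numerator of $Q_v(\tau^*)$ is $(\tau_1-\tau_2)^2+\tau_3^2-2\tau_3(\tau_1+\tau_2)>0$. So there are two simple zeros. Each puncture is surrounded by a half infinite cylinder with period $\pm\pi\sqrt{\tau_e}$, which is real or imaginary. By the residue theorem, a saddle connection which joins the two zeros has the period $\frac\pi2(\pm\sqrt{\tau_1}\pm\sqrt{\tau_2}\pm\sqrt{\tau_3})$. By (A) this is neither real nor imaginary. So the boundary of each cylinder consists of loops at one zero. Only three geodesics parallel to a given line leave a simple zero, so the boundary is a single loop.

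These zeros and loops persist for large $M$. They account for all $4g-4$ zeros of $x(0)$, and the two loops belonging to an edge bound a simple cylinder.
\end{pf}

\newsection {\bf The sphere $S^3$.}
Let $0<\varphi<\pi$. Start with two triangles glued along their boundaries, and subdivide $g-2$ times a face into three. We use the dual graph of this triangulation of $S^2$. Its flows are the edge vectors of the placements of the $g+1$ vertices of the triangulation in $\R^3$. Near a generic placement the edge lengths are local coordinates on $\cY$, since each new vertex is located by its distances from three earlier ones.

Colour the vertices inductively with $1,2,3,4$, so that neighbours have different colours. Give negative weights to the edges coloured $\{1,2\}$ or $\{3,4\}$. Every triangle has exactly one such edge. So a generic placement gives a flow $F^*$ whose weights $\tau^*$ satisfy (A).

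Let $F^\pm$ be the flows near $F^*$ with the weights $\tau(e^{\pm i\varphi})$. We claim that (C2) follows from
\begin{equation}\label{S3}
\theta_e(-\varphi)=\theta_e(F^-),\qquad\theta_e(\varphi)=\theta_e(F^+)+4\pi n_e,\qquad n_e\in\Z .
\end{equation}
By section~\ref{vertex} the monodromy is then trivial at $s=\pm\varphi$. Continue the path $(\kappa,\tau,\theta)$ along a short path of flows from $F^+$ to $F^-$. The result is homotopic to a segment on which only $\theta$ changes. On it every gluing rotation makes an even number of full turns, which proves the claim.

Take $m_e=1$. Since $\alpha_e=1$ at $s=\pm\varphi$, the first equation in \eqref{S3} determines $\gamma$. The second becomes
\[
\Theta_e(\varphi;u,j)-\Theta_e(-\varphi;u,j)=4\pi n_e/M+O(1/M),
\]
with the error estimated in $C^1$. Choose $n_e$ such that $4\pi n_e/M$ tends to the value of the left hand side at $(\tau^*,0)$. By \eqref{Theta}, its derivative in $u$ is diagonal there, with entries $4\eps\log(1/\eps)\sin\varphi+O(\eps)\neq0$. The implicit function theorem gives the hypothesis of Lemma~\ref{reduce}.

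\newsection {\bf Euclidean space, $g\ge3$.}
Let $\varphi=0$. For $j=0$ we write $\partial_s\Theta_e|_{s=0}=2L(u_e)$. By \eqref{Theta},
\begin{equation}\label{L}
L\to1,\qquad0<L'\to0\qquad(\eps\to0).
\end{equation}
As $\kappa=O(s^2)$, condition (C2) holds if $(\tau,\theta)$ agrees to first order at $s=0$ with the weights and angles of a curve of flows. Let this curve have the position $F$ and the velocity $M\dot F$. The equations of order zero determine $u$ and $\gamma$. The remaining ones are $6g-6$ equations for $(F,\dot F)\in T\cY$. Divided by $M$, they converge in $C^1$ to
\begin{equation}\label{limit}
d\tau_e(\dot F)=0,\qquad d\theta_e(\dot F)=2m_eL(\tau_e(F)).
\end{equation}
By the implicit function theorem it suffices to find a nondegenerate solution of \eqref{limit} whose weights satisfy (A).

The first equation says that each triangle moves rigidly. So $\dot F_{v,e}=p_v\times F_{v,e}$ for unique vectors $p_v\in\R^3$. Then $p_{v'}-p_v$ is parallel to $n_{v,e}$, and its component in this direction is $d\theta_e(\dot F)$, up to an irrelevant common sign. Hence \eqref{limit} is equivalent to
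\[
p_{v'}-p_v=2m_eL(\tau_e)\,n_{v,e},\qquad\sum_e\tau_en_{v,e}=0 .
\]
The same holds for the linearized systems, since the linear algebra at each vertex has constant rank. These equations say that $p$ is a critical point of $\sum_eV_e(\ell_e)$, where $\ell_e=|p_{v'}-p_v|$ and $V_e'$ is the inverse function of $2m_eL$. With $\omega_e=\tau_e/\ell_e$ and $\eta_e=\dot p_{v'}-\dot p_v$, the Hessian is
\begin{equation}\label{hess}
\sum_e\omega_e|\eta_e|^2+\sum_e(V_e''-\omega_e)\langle\eta_e,n_{v,e}\rangle^2 .
\end{equation}
Euclidean motions of $p$ do not change the point of $T\cY$. We need a critical point at which they span the kernel of \eqref{hess}.

We use a stressed polygon, as in Connelly's work \cite{Co}. Put $r=g-1$. Our graph consists of the sides and the diameters of a regular $2r$-gon. It is in equilibrium for $\omega_e=1$ on the sides and $\omega_e=\cos(\pi/r)-1$ on the diameters. The quotient of the two weights $\omega_e\ell_e$ is $-2\sin(\pi/2r)$. This is an algebraic integer in $(-2,0)$, so neither it nor its inverse equals $1-n^2$. Linear maps preserve the equilibrium. Let $p$ be the image of the polygon under a generic linear map of its plane close to the identity. Then $\tau^*_e=\omega_e\ell_e$ satisfies (A), and $p$ is a critical point for $m_e=\ell_e/(2L(\tau_e^*))$.

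On the $k$-th Fourier mode the first form in \eqref{hess} has the eigenvalue
\[
2-2\cos(\pi k/r)\quad(k\mbox{ even}),\qquad2\cos(\pi/r)-2\cos(\pi k/r)\quad(k\mbox{ odd}).
\]
So it is nonnegative, and vanishes exactly if $\dot p_v$ is an affine function of $p_v$. By \eqref{L}, $V_e''>\omega_e$ for small $\eps$. The edges have at least three directions. Hence an affine $\dot p$ on which the second form vanishes is an infinitesimal Euclidean motion. So the solution is nondegenerate, and Lemma~\ref{reduce} applies.

\newsection\label{genus2}{\bf Euclidean space, $g=2$.}
Let $\varphi=0$ and take two vertices joined by three edges. There is no equilibrium of the previous kind. We start instead from the degenerate triangle $\tau^*=(2,3,-5)$, which satisfies (A). We then dress both trinoids at a point where their monodromy is reducible; compare \cite{KSS}. Put
\[
d(\kappa,\tau)=\frac2\kappa(\alpha_1+\alpha_2+\alpha_3-3)=\sum_e\tau_e-\frac\kappa4\sum_e\tau_e^2+O(\kappa^2).
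\]
Near $(0,\tau^*)$, the right hand side of \eqref{cross} is $d$ times a holomorphic function which is positive for real arguments. Moreover $\mathsf B\ne0$, because for $\kappa=0$ the functions $Z_1$ and $Z_2$ vanish at different punctures. So $\mathsf A$, $\mathsf B$, $\mathsf D$ and $\mathsf C/d$ are holomorphic and nonzero. This has two consequences.
\begin{description}
\item[(1)] Section~\ref{vertex} applies for real $(\kappa,\tau)$ with $d>0$. By \eqref{cdef}, $c_{v,e}c_{v',e}/d$ is holomorphic and nonzero near $(0,\tau^*)$.
\item[(2)] The transition maps between the coordinates $d\cdot Z_{v,e}$ at a vertex are holomorphic at $d=0$. Hence $\rho[a,T]$ remains a family across a zero of $d$, if all $d^2T_e$ are holomorphic and nonzero there.
\end{description}

Put $u_3=-u_1-u_2+\eta/M^2$ and $c(u)=\frac\eps4\sum u_e^2$, with $\eta$ near $c(\tau^*)$. For $s=s'/M$ and $\|j\|<M^{-3}$ we get
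\[
M^2d=\eta+c(u)\,s'^2+O(1/M).
\]
For $M=\infty$, the only zero of $d(\kappa(\lambda),\tau(\lambda))$ near $S^1$ is a double zero at $\lambda=1$. So for large $M$ this function is positive on $S^1$ and has, in a fixed annulus, exactly two simple zeros, $\lambda_*$ and $1/\bar\lambda_*$, where
\[
\lambda_*=1-M^{-1}\sqrt{\eta/c(u)}+O(M^{-2}).
\]
In \eqref{Tdef} we now multiply $T_e$ by
\[
W_e=\Big(\frac{k_e+k_e(\lambda_*)}{k_e-k_e(\lambda_*)}\Big)^2
\]
and add $\alpha_e^{-1}\log W_e$ to $\log t_e$. The three conditions on $h_e$ stay the same. The factor $W_e$ behaves like $U_e^{-2}$ on $\eps\Delta_2$, near $b_e$, and under the change of sign of $k_e$. It has a double pole at $\lambda_*$ and is finite and nonzero elsewhere. By (1) and (2), $\rho[a,T]$ is again a family near $\Omega$ which satisfies (C1).

Near $S^1$, the product $c_{v,e}c_{v',e}W_e$ is $(1-\bar\lambda_*\lambda)/(\lambda-\lambda_*)$ times a nonvanishing holomorphic function. The first factor has modulus one on $S^1$. The second converges on a fixed annulus as $M\to\infty$, together with its derivatives in $(u_1,u_2,\eta)$, and its limit does not vanish. So $h_e$ changes by a bounded amount, and \eqref{tsmall} and Lemma~\ref{reduce} remain valid. In place of \eqref{theta} we obtain
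\[
\partial_s\theta_e(0)=2M_eL(u_e)-\frac{1-|\lambda_*|^2}{|1-\lambda_*|^2}+O(1)
=2M\Big(m_eL(u_e)-\sqrt{c(u)/\eta}+O(1/M)\Big).
\]
The error is estimated in $C^1$ with respect to $(u_1,u_2,\eta)$, and all derivatives in $(l,j)$ are bounded by powers of $M$.

For this graph a flow is just a triangle. Its weights are coordinates on $\cY$, and its dihedral angles are constant. The triangle with the weights $\tau(1)$ is nondegenerate, since $d>0$. So, after adjusting $\gamma$, condition (C2) follows from $\partial_s\theta_e(0)=0$, $e=1,2,3$. In the limit these equations read
\[
m_eL(u_e)=\sqrt{c(u)/\eta},\qquad u_1+u_2+u_3=0 .
\]
For $m_e=1/L(\tau_e^*)$ they are solved by $u=\tau^*$, $\eta=c(\tau^*)$. In the linearized system the three numbers $m_eL'(\tau_e^*)\dot u_e$ are equal, while $\sum\dot u_e=0$. As $L'>0$, we get $\dot u=0$ and then $\dot\eta=0$. The implicit function theorem and Lemma~\ref{reduce} apply once more. This completes the proof of Proposition~\ref{seed}.\hfill$\Box$

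\appendix
\section{Appendix}

In this appendix we prove Theorem~\ref{DPWth}. We use Grauert's theorem that holomorphic $G$-bundles over open Riemann surfaces are trivial, and the Birkhoff and Iwasawa decompositions \cite{PS}.

\newsection
The family belonging to a solution is defined on a punctured disk $0<|\lambda|<1+\delta$ and is nonelementary near $0$. Its metabelian members therefore form a discrete set. All other members are irreducible and have trivial centralizer. We cover the punctured disk by domains of local lifts, one of them being the given lift near $S^1$, such that the overlaps avoid the discrete set. On the overlaps the lifts differ by unique holomorphic conjugations, and these form a cocycle. So there are a global lift $\rho_\lambda$ and a holomorphic map $C(\lambda)\in G$ near $S^1$, such that $\rho^u=C\rho C^{-1}$ satisfies (C1) and (C2).

\newsection
For small $\lambda$ we realize $X_\lambda$ on $\Sigma$ by smooth Beltrami coefficients which are holomorphic in $\lambda$. Then there are reference charts $z_\lambda$ which are smooth on $\Sigma$ and holomorphic in $\lambda$. On the universal cover let $\psi_1,\psi_2$ be the solutions of \eqref{ode} with projective monodromy $\rho_\lambda$. They are unique up to a common factor. The matrix $Y$ with the rows $(\lambda\psi_i',\psi_i)$ defines a map to $G$, holomorphic for small $\lambda\neq0$, with
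\begin{equation}\label{xi}
Y^{-1}dY=\begin{pmatrix}0&\lambda^{-1}\\-q_\lambda&0\end{pmatrix}dz_\lambda .
\end{equation}
A change of chart multiplies $Y$ from the right by a map to $G$ which is holomorphic at $\lambda=0$.

\newsection
For each point of the cover we use $Y$ as a transition function over the disk $|\lambda|<1+\delta$. The resulting bundle is trivial. So $Y=Y_-B_0$, with $Y_-$ holomorphic on the whole punctured disk and $B_0$ holomorphic near $0$. By the Birkhoff decomposition near the identity, the factors can locally be chosen to depend smoothly on the point. Let $CY_-=FB_1$ be the Iwasawa decomposition on $S^1$.

Thus $F$ is a loop in $K$, and $C^{-1}F$ extends holomorphically to $0<|\lambda|<1$. Near $0$ this extension equals $YB$, with $B$ holomorphic at $0$. These properties determine $F$ up to a right factor in $K$ which is independent of $\lambda$. Up to such a factor, a deck transformation $\gamma$ therefore changes $F$ into $\rho^u(\gamma)F$. We use this freedom to make $B|_{\lambda=0}$ upper triangular.

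The form $F^{-1}dF$ is holomorphic on the punctured disk and skew hermitian on $S^1$. Near $0$ it is the gauge transform of \eqref{xi} by $B$. Hence, with $z=z_0$,
\begin{equation}\label{lax}
F^{-1}dF=\begin{pmatrix}\omega&\lambda^{-1}a\,dz+\bar b\,d\bar z\\-b\,dz-\lambda\bar a\,d\bar z&-\omega\end{pmatrix},
\qquad a\ne0,\qquad ab\,dz^2=q,
\end{equation}
where $\omega$ is an imaginary one form independent of $\lambda$.

\newsection
Equation \eqref{lax} is the untwisted form of the equation of an extended CMC frame; see \cite{Bo} and the appendix of \cite{DH}. The Sym--Bobenko formulas are
\[
f=\partial_sF\cdot F^{-1}\big|_{s=0}\in{\bf su}(2)=\R^3,\qquad f=F(e^{i\varphi})F(e^{-i\varphi})^{-1}\in{\bf SU}(2)=S^3,
\]
where in the second case $F$ is lifted to ${\bf SU}(2)$ along the arc $|s|\le\varphi$. Neither formula depends on the choices made. They define conformal CMC maps, whose metric is a positive constant multiple of $|a|^2|dz|^2$, and whose Hopf differential is a nonzero constant multiple of $ab\,dz^2$. As $a\neq0$, there are no branch points. In $S^3$ the mean curvature is $\cot\varphi$ for a suitable orientation. In $\R^3$ it is a fixed nonzero number, which can be changed to $H$ by a homothety. Finally, (C2) says that $f$ is invariant under deck transformations. So $f$ is defined on $X$.\hfill$\Box$

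\end{document}
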